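\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Lee--Yang Zeros of Ising Ferromagnets in Arbitrary Fields\\ and Application to Critical Behavior in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an Ising ferromagnet on any finite graph, with zero-field susceptibility $\chi$. We prove that its partition function has no zeros within distance $\frac{3}{16}\chi^{-3/2}$ of the set of \emph{all} real external fields, including fields of both signs. The power $3/2$ is optimal. As a consequence, the Lee--Yang gap of the Ising model on $\Z^d$ is of order $(\beta_c-\beta)^{3/2}$ for $d\ge5$, and of this order up to logarithmic factors for $d=4$, as scaling theory predicts. We also extend Aizenman's tree diagram bound, with its original constant, to arbitrary fields. Finally, we show that for $d\ge5$ the critical fluctuations are Gaussian under every boundary condition and every external field.
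\end{abstract}

\section{Introduction}

The Lee--Yang theory describes a phase transition as the approach of complex zeros of the partition function to the real axis. An Ising ferromagnet on a finite set $V$, with couplings $J_{xy}=J_{yx}\ge0$ and external field $z\in\C^V$, has partition function
$$
Z(z)=\sum_{\sigma\in\{-1,1\}^V}\exp\Big(\tfrac12\sum_{x\ne y}J_{xy}\sigma_x\sigma_y+\sum_xz_x\sigma_x\Big).
$$
If the field is constant, all zeros are purely imaginary \cite{LY}. On $\Z^d$ at an inverse temperature $\beta<\beta_c$, they keep a distance $\theta(\beta)>0$ from the origin, uniformly in the volume \cite{Ott,JN}. This distance is the \emph{Lee--Yang gap}. It is also the radius of convergence of the free energy as a power series in the field \cite{JN}.

Scaling theory predicts that the gap closes like $(\beta_c-\beta)^{\Delta}$, with $\Delta=3/2$ in dimensions $d\ge4$; see \cite{KG,IPZ}. The mean-field values of the exponents for the susceptibility and the magnetization were established in the 1980s \cite{Aiz,AG,AF}. Those results concern real fields, and they yield an upper bound on the gap. A lower bound must exclude every zero, however small its effect on the real axis, so it requires control of all cumulants at once. To our knowledge, no lower bound of the predicted order was known. Our main result supplies one.

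\begin{theorem}[Informal version of Theorem~\ref{t:gap}]
The Lee--Yang gap of the nearest-neighbor Ising model on $\Z^d$ is of order $(\beta_c-\beta)^{3/2}$ for $d\ge5$. For $d=4$ the same holds up to powers of $\log\frac1{\beta_c-\beta}$.
\end{theorem}

The proof removes one vertex at a time, using the recursion of Weitz \cite{Weitz}. Each removal creates real fields of both signs, so the induction has to cover all real fields. Neither the Lee--Yang theorem nor the positivity of random currents is available in that generality. We use instead the inequality of Ding, Song and Sun \cite{DSS}, which bounds the linear response in any field by the zero-field two-point function $G(x,y)$. The resulting statement holds on every graph, with no bound on the degrees or the couplings.

\begin{theorem}[Short version of Theorem~\ref{t:abstract}]
Let $\chi=\max_x\sum_yG(x,y)$. Then $Z(z)\ne0$ whenever $|\im z_x|<\frac3{16}\chi^{-3/2}$ for all $x\in V$.
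\end{theorem}

The difficulty is that a field destroys the spin-flip symmetry, so the recursion has a quadratic term. Treating this term as an error gives only $\chi^{-2}$, as explained in Section~\ref{s:naive}. We remove the loss by confining the complex perturbations to discs \emph{tangent} to the real axis. Real M\"obius maps preserve this family of discs, and each step of the recursion agrees with such a map to second order.

The same idea has a second application. Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved that zero-field scaling limits are Gaussian for $d\ge5$. We extend the tree diagram bound behind this result to arbitrary fields (Theorem~\ref{t:tree}). We also prove that the limits are Gaussian in every field and under every boundary condition (Theorem~\ref{t:trivial}). This covers Dobrushin boundary conditions and every realization of a random field.

\begin{remark}
Complex versions of Weitz's recursion have been used to locate zeros on graphs of bounded degree, for example in \cite{PR,LSS,SS}. Those arguments rest on contraction of the recursion on a tree, which on $\Z^d$ fails before $\beta_c$ is reached. The use of tangent discs is classical in complex analysis, where it appears in Julia's lemma. The passage from zero-free regions to normal approximation is also well known \cite{LPRS,MS}.
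\end{remark}

The paper is organized as follows. Section~\ref{s:prelim} recalls the correlation inequalities and the recursion. Section~\ref{s:abstract} proves the zero-free region and states the tree diagram bound. Section~\ref{s:results} states the applications. The tree diagram bound is proved in Section~\ref{s:tree}, the results on cumulants and Gaussian limits in Section~\ref{s:cumulants}, and the bounds on the gap in Section~\ref{s:gap}. Section~\ref{s:naive} compares the method with simpler ones.

In dimension four, Aizenman and Duminil-Copin \cite{ADC} proved Gaussianity at zero field through a logarithmic improvement of the tree diagram bound. We do not obtain such an improvement in general fields, and our Gaussian limit theorem is restricted to $d\ge5$.

\section{Preliminaries}\label{s:prelim}

\subsection{Effective Fields and Influences}

Fix $V$ and the couplings $J$. For $W\subset V$, let $Z_W(z)$ be the partition function of the model restricted to $W$, with $Z_\emptyset=1$ and $Z=Z_V$. Vectors indexed by $V$ are restricted to $W$ without change of notation. Inequalities between vectors, and powers of vectors, are taken entrywise.

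For a real field $h$ we write $\langle\cdot\rangle_h$, $\mathbb P_h$ and $\Cov_h$ for expectation, probability and covariance in the model on $V$. The same formula defines $\langle\cdot\rangle_z$ for complex $z$ with $Z(z)\neq0$. Put
$$
G(x,y)=\langle\sigma_x\sigma_y\rangle_0,\qquad \chi=\max_{x\in V}\sum_{y\in V}G(x,y)\ge1 .
$$

For $o\in W$, let $Z_W^{o,\pm}(z)$ be the part of the sum $Z_W(z)$ in which $\sigma_o=\pm1$. For real $h$, the \emph{effective field} at $o$ and the \emph{influence} of $x\in W$ on $o$ are
$$
H_o^W(h)=\frac12\log\frac{Z_W^{o,+}(h)}{Z_W^{o,-}(h)},\qquad I_h^W(o,x)=\frac{\partial H_o^W}{\partial h_x}(h).
$$
Thus $2I_h^W(o,x)$ is the difference between the conditional means of $\sigma_x$ given $\sigma_o=1$ and given $\sigma_o=-1$. In particular $I^W_h(o,o)=1$. Since $\langle\sigma_o\rangle_h=\tanh H^V_o(h)$, we have
\begin{equation}\label{e:cov}
\Cov_h(\sigma_o,\sigma_x)=\big(1-\langle\sigma_o\rangle_h^2\big)\,I^V_h(o,x).
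\end{equation}

\subsection{Correlation Inequalities}

Griffiths' inequalities \cite{Gri} state that, for nonnegative fields, the correlations $\langle\prod_{x\in A}\sigma_x\rangle_h$ are nonnegative and nondecreasing in the couplings and the fields. The FKG inequality \cite{FKG} gives $\Cov_h(\sigma_x,\sigma_y)\ge0$ in every real field. Our main external input is the following theorem.

\begin{theorem}[Theorem 1.1 in \cite{DSS}]\label{t:DSS}
For every finite Ising ferromagnet, every $h\in\R^V$, every $k\in[0,\infty)^V$ and every $x\in V$,
$$
\langle\sigma_x\rangle_{h+k}-\langle\sigma_x\rangle_{h-k}\le\langle\sigma_x\rangle_{k}-\langle\sigma_x\rangle_{-k}.
$$
\end{theorem}

Apply it to the model on $W$, with $k$ supported at $o$ and $k_o\to\infty$. This gives $I^W_h(o,x)\le I^W_0(o,x)$, and the right side is the zero-field two-point function on $W$. Together with the FKG and Griffiths inequalities, we obtain
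\begin{equation}\label{e:cap}
0\le I_h^W(o,x)\le G(o,x)\qquad\text{for all }W\subset V,\ h\in\R^W,\ o,x\in W .
\end{equation}

\subsection{The Weitz Recursion}

For $K\ge0$ define
$$
\phi_K(u)=\frac12\log\frac{\cosh(u+K)}{\cosh(u-K)},
$$
taking the branch that is holomorphic in the strip $|\im u|<\pi/2$ and real on $\R$. Its derivative is
\begin{equation}\label{e:phiprime}
\phi_K'(u)=\frac{\tanh(u+K)-\tanh(u-K)}2=\frac{\sinh2K}{\cosh2K+\cosh2u}.
\end{equation}

Fix $o\in W$. List $W'=W\setminus\{o\}$ as $x_1,\dots,x_\ell$, and put $K_j=J_{ox_j}$. Let $b_j\in\R^{W'}$ take the value $K_m$ at $x_m$ for $m<j$, the value $0$ at $x_j$, and the value $-K_m$ at $x_m$ for $m>j$. These vectors do not depend on the external field.

\begin{lemma}[\cite{Weitz}]\label{l:weitz}
Let $z\in\C^W$. Suppose that for each $j$ both numbers $Z_{W'}^{x_j,\pm}(z+b_j)$ are nonzero, and that
$$
Z_{W'}^{x_j,+}(z+b_j)=e^{2u_j}Z_{W'}^{x_j,-}(z+b_j)\quad\text{with }|\im u_j|<\pi/2 .
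$$
Then both numbers $Z_W^{o,\pm}(z)$ are nonzero, and
$$
Z_W^{o,+}(z)=e^{2u}Z_W^{o,-}(z),\qquad\text{where }u=z_o+\sum_{j=1}^\ell\phi_{K_j}(u_j).
$$
\end{lemma}

\begin{proof}
The case $\ell=0$ is clear. Otherwise put $Y_j^\pm=Z_{W'}(z+b_j\pm K_j\delta_{x_j})$. Summing over the spin at $x_j$ gives
$$
Y_j^\pm=2e^{u_j}\cosh(u_j\pm K_j)\,Z_{W'}^{x_j,-}(z+b_j).
$$
Hence $Y_j^\pm\ne0$ and $Y_j^+/Y_j^-=e^{2\phi_{K_j}(u_j)}$. By the choice of the $b_j$, we have $Y_j^+=Y_{j+1}^-$, $Z_W^{o,+}(z)=e^{z_o}Y_\ell^+$ and $Z_W^{o,-}(z)=e^{-z_o}Y_1^-$. The product of the ratios telescopes.
\end{proof}

For a real field $h$, we abbreviate
$$
H_j=H^{W'}_{x_j}(h+b_j),\qquad w_j=\phi_{K_j}'(H_j)\in[0,1),\qquad I_j(x)=I^{W'}_{h+b_j}(x_j,x).
$$
The lemma and the chain rule give
\begin{equation}\label{e:rec}
H_o^W(h)=h_o+\sum_j\phi_{K_j}(H_j),\qquad I^W_h(o,x)=\sum_jw_jI_j(x)\quad(x\in W').
\end{equation}

\section{The Abstract Result}\label{s:abstract}

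\begin{theorem}[The abstract result]\label{t:abstract}
Let $g,\psi\in[0,\infty)^V$ satisfy
\begin{equation}\label{e:super}
G(g+\psi^3)\le\psi\le\tfrac12\one .
\end{equation}
Then for every $h\in\R^V$ and every $o\in V$,
\begin{equation}\label{e:conclusion}
Z(h+ig)\ne0\qquad\text{and}\qquad\im\langle\sigma_o\rangle_{h+ig}\ge0 .
\end{equation}
In particular, \eqref{e:conclusion} holds for every $g\in[0,a]^V$, where
\begin{equation}\label{e:a}
a=\tfrac38\,\chi^{-3/2}.
\end{equation}
Furthermore, $Z(z)\neq0$ whenever $|\im z_x|<a/2$ for all $x\in V$.
\end{theorem}

For $r\ge0$, let
$$
\D(r)=\{\zeta\in\C:|\zeta|^2\le r\im\zeta\}
$$
be the closed disc with center $ir/2$ and diameter $r$. These discs increase with $r$, and $\D(r)+\D(r')=\D(r+r')$. For $r>0$, a nonzero $\zeta$ lies in $\D(r)$ exactly when $\im(-1/\zeta)\ge1/r$. The next lemma shows that one step of the recursion multiplies the diameter by the real derivative, up to a cubic error.

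\begin{lemma}\label{l:disc}
Let $K\ge0$, $u\in\R$ and $w=\phi_K'(u)$. If $0\le r\le1/2$ and $\zeta\in\D(r)$, then
$$
\phi_K(u+\zeta)-\phi_K(u)\in\D\big(w(r+r^3)\big).
$$
\end{lemma}

\begin{proof}
We may assume that $K>0$ and $\zeta\ne0$, so that $w>0$ and $0<\im\zeta\le|\zeta|\le r$. Write $\xi=\phi_K(u+\zeta)-\phi_K(u)$. In the strip $|\im s|\le1/2$ we have $\re\cosh2s>0$. By \eqref{e:phiprime}, $|\phi_K'|\le1$ and $\re\phi_K'>0$ there. Integrating $\phi_K'$ along the segment from $u$ to $u+\zeta$ gives $|\xi|\le1/2$. Integrating it vertically from $u+\re\zeta$ gives $\im\xi>0$.

Put $p=\tanh(u+K)$ and $q=\tanh(u-K)$, so that $w=(p-q)/2$, and put $\rho=(p+q)/2$. The addition formula for $\cosh$ gives $e^{2\xi}=(1+p\tanh\zeta)/(1+q\tanh\zeta)$. Equivalently,
\begin{equation}\label{e:mobius}
w\coth\xi=\coth\zeta+\rho .
\end{equation}
Since $\rho$ is real, it disappears when we take imaginary parts.

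It remains to compare $\coth s$ with $1/s$. Their difference is $\lambda(s)=\sum_{n\ge1}2s/(s^2+\pi^2n^2)$. For $|s|\le1/2$ and $\im s\ge0$,
$$
0\le\im\frac{s}{s^2+\pi^2n^2}=\frac{(\pi^2n^2-|s|^2)\im s}{|s^2+\pi^2n^2|^2}\le\frac{\im s}{9n^2}.
$$
Summing over $n$ shows that $0\le\im\lambda(s)\le\frac12\im s$. We apply the lower bound at $\xi$ and the upper bound at $\zeta$, and obtain
$$
\im\Big(-\frac1\xi\Big)\ge\im(-\coth\xi)=\frac{\im(-\coth\zeta)}{w}\ge\frac1w\Big(\frac1r-\frac r2\Big)\ge\frac1{w(r+r^3)} .
$$
The last step uses $(1-r^2/2)(1+r^2)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:abstract}]
Put $\tilde g=g+\psi^3$. For $o\in W\subset V$ and $h\in\R^W$, define
$$
r^W_o(h)=g_o+\sum_{x\in W\setminus\{o\}}I^W_h(o,x)\,\tilde g_x .
$$
By \eqref{e:cap} and \eqref{e:super},
\begin{equation}\label{e:radius}
r^W_o(h)\le(G\tilde g)_o\le\psi_o\le\tfrac12 .
\end{equation}
We prove the following claim by induction on $|W|$, simultaneously for all $o\in W$ and all $h\in\R^W$. Both numbers $Z_W^{o,\pm}(h+ig)$ are nonzero, and
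\begin{equation}\label{e:claim}
\frac{Z_W^{o,+}(h+ig)}{Z_W^{o,-}(h+ig)}=e^{2(H_o^W(h)+\zeta)}\qquad\text{for some }\zeta\in\D\big(r_o^W(h)\big).
\end{equation}

If $W=\{o\}$, take $\zeta=ig_o$. In general, apply the induction hypothesis to the set $W'$, the vertex $x_j$ and the real field $h+b_j$. It provides $\zeta_j\in\D(r_j)$, where $r_j=r_{x_j}^{W'}(h+b_j)\le\psi_{x_j}\le1/2$. Thus Lemma~\ref{l:weitz} applies with $z=h+ig$ and $u_j=H_j+\zeta_j$. Together with the first identity in \eqref{e:rec}, it gives the nonvanishing, and the formula in \eqref{e:claim} with
$$
\zeta=ig_o+\sum_j\big[\phi_{K_j}(H_j+\zeta_j)-\phi_{K_j}(H_j)\big].
$$
By Lemma~\ref{l:disc}, $\zeta$ lies in the disc $\D(r)$ with $r=g_o+\sum_jw_j(r_j+r_j^3)$. Since $I_j(x_j)=1$,
$$
r_j+r_j^3\le r_j+\psi_{x_j}^3=\sum_{x\in W'}I_j(x)\,\tilde g_x .
$$
The second identity in \eqref{e:rec} now gives $r\le r_o^W(h)$. This proves the claim.

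Take $W=V$. By \eqref{e:radius}, $u=H^V_o(h)+\zeta$ satisfies $0\le\im u\le1/2$. Hence
$$
Z(h+ig)=(1+e^{2u})Z_V^{o,-}(h+ig)\ne0,
$$
and $\langle\sigma_o\rangle_{h+ig}=\tanh u$ has nonnegative imaginary part. This is \eqref{e:conclusion}.

If $g\in[0,a]^V$, take $\psi=\frac12\chi^{-1/2}\one$. Then $g+\psi^3\le\frac12\chi^{-3/2}\one$, so \eqref{e:super} holds.

For the last assertion, consider the open connected set
$$
B=(0,a)^V\cup(-a,0)^V\cup\Big\{y\in\R^V:\sum_x|y_x|<\pi/2\Big\}.
$$
The function $Z$ has no zeros in $\R^V+iB$. For the first part of $B$ this was just proved, and for the second it follows by conjugation. On the third part, every term of $Z$ has positive real part. Bochner's tube theorem \cite[Theorem 2.5.10]{Hor} states that a function holomorphic on a tube with open connected base extends holomorphically to the tube over the convex hull of the base. The extension of $1/Z$ still has product $1$ with $Z$, so $Z$ has no zeros in the larger tube. The convex hull contains every $y\in(-a/2,a/2)^V$, since $y$ is the midpoint of the two points $y\pm\frac a2\one$.
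\end{proof}

The infinitesimal form of this argument gives an inequality with a sharp constant. For a random variable $X$, let $\kappa_k(X)$ denote its $k$th cumulant.

\begin{theorem}[Tree diagram bound]\label{t:tree}
Let $v\in[0,\infty)^V$ be nonzero, and let $X=\sum_xv_x\sigma_x$. In every real field $h$,
$$
-\kappa_4(X)+\frac{3\,\kappa_3(X)^2}{2\,\kappa_2(X)}\le2\sum_{x\in V}\Cov_h(X,\sigma_x)\,(Gv)_x^3\le2\sum_{x\in V}(Gv)_x^4 .
$$
\end{theorem}

At $h=0$ the third cumulant vanishes. The statement is then Aizenman's bound $-U_4(y_1,\dots,y_4)\le2\sum_x\prod_jG(x,y_j)$ on the fourth Ursell function \cite{Aiz}, summed against the weights $v$. For a single spin, the first inequality is an equality in every field.

\section{Lattice Models and Results on Critical Behavior}\label{s:results}

\subsection{The Ising Model on $\Z^d$}

For a finite set $\Lambda\subset\Z^d$, take $V=\Lambda$, with $J_{xy}=\beta$ for nearest neighbors and $J_{xy}=0$ otherwise. A boundary condition amounts to a real field on the inner boundary of $\Lambda$. Let $\Lambda_L=[-L,L]^d\cap\Z^d$.

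We write $\chi(\beta)=\sum_x\langle\sigma_0\sigma_x\rangle$ for the zero-field susceptibility in the infinite-volume free state. We write $m(\beta,t)$ for the infinite-volume magnetization in the constant field $t>0$. By Griffiths' inequalities, the constant $\chi$ of every finite $\Lambda$ is at most $\chi(\beta)$.

We use three published results. The constants $c,C>0$ depend only on $d$, and $\varepsilon=\beta_c-\beta$.
\begin{enumerate}
\item[(A)] Let $\beta_c/2\le\beta<\beta_c$. Then $c/\varepsilon\le\chi(\beta)\le C/\varepsilon$ if $d\ge5$ \cite{Aiz}, and $c/\varepsilon\le\chi(\beta)\le C\varepsilon^{-1}\log(1/\varepsilon)$ if $d=4$ \cite{AG}.
\item[(B)] Let $t>0$. Then $m(\beta_c,t)\le Ct^{1/3}$ if $d\ge5$, and $m(\beta_c,t)\le Ct^{1/3}\log^C(3+1/t)$ if $d=4$ \cite{AF}.
\item[(C)] Let $d\ge3$ and $\beta\le\beta_c$. The infrared bound \cite{FSS} implies $\langle\sigma_0\sigma_x\rangle\le C(1+|x|)^{2-d}$; see \cite[Section 5]{ADC}. Hence the box $\Lambda_L$ has $\chi\le CL^2$.
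\end{enumerate}

\subsection{Cumulants and Normal Approximation}

We begin with a consequence of Theorem~\ref{t:abstract} that holds for every ferromagnet. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{t:cumulant}
Let $v\in[0,1]^V$ be nonzero, let $X=\sum_xv_x\sigma_x$, and let $a$ be as in \eqref{e:a}. In every real field $h$,
\begin{equation}\label{e:cumulant}
|\kappa_k(X)|\le k!\,a^{2-k}\kappa_2(X)\qquad(k\ge2).
\end{equation}
Moreover, with an absolute constant $C_0$,
\begin{equation}\label{e:BE}
\sup_{s\in\R}\Big|\mathbb P_h\Big(\frac{X-\langle X\rangle_h}{\sqrt{\kappa_2(X)}}\le s\Big)-\Phi(s)\Big|\le\frac{C_0\,\chi^{3/2}}{\sqrt{\kappa_2(X)}} .
\end{equation}
\end{theorem}

The range of the couplings plays no role here. We therefore obtain analyticity in the field, proved by Ott \cite{Ott} for short-range models, with no assumption on the rate of decay of the interaction.

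\begin{corollary}\label{c:analytic}
Consider any translation-invariant, summable, ferromagnetic pair interaction on $\Z^d$. Let $\beta_c$ be its threshold for spontaneous magnetization. For every $\beta<\beta_c$, the pressure is an analytic function of the constant field $t$ in the disc $|t|<\frac38\chi(\beta)^{-3/2}$, and this disc has positive radius.
\end{corollary}

\subsection{Main Result on the Lee--Yang Gap}

For the nearest-neighbor model, define
\begin{align*}
\theta(\beta)&=\inf\{t>0:Z_\Lambda(it\one)=0\text{ for some finite }\Lambda\},\\
\theta_*(\beta)&=\inf\{t>0:Z_\Lambda(h+it\one)=0\text{ for some finite }\Lambda\text{ and some }h\in\R^\Lambda\}.
\end{align*}
The first quantity is the Lee--Yang gap. The second is the smallest gap that any boundary condition or real field can produce. Taking $\Lambda$ to be a single site shows that $\theta_*\le\theta\le\pi/2$.

\begin{theorem}\label{t:gap}
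Let $\beta_c/2\le\beta<\beta_c$ and $\varepsilon=\beta_c-\beta$. If $d\ge5$, then
$$
c\,\varepsilon^{3/2}\le\theta_*(\beta)\le\theta(\beta)\le C\varepsilon^{3/2}.
$$
If $d=4$, then
$$
c\,\varepsilon^{3/2}\log^{-3/2}(1/\varepsilon)\le\theta_*(\beta)\le\theta(\beta)\le C\varepsilon^{3/2}\log^{C}(1/\varepsilon).
$$
The constants depend only on $d$. In particular, the gap exponent exists and equals $3/2$ for every $d\ge4$.
\end{theorem}

By (A), the upper bound for $d\ge5$ shows that the power of $\chi$ in Theorem~\ref{t:abstract} cannot be improved.

\subsection{Gaussian Scaling Limits in Arbitrary Fields}

For a bounded function $f:[-1,1]^d\to\R$ and a field $h\in\R^{\Lambda_L}$, define
$$
T_L(f)=L^{-(d+2)/2}\sum_{x\in\Lambda_L}f(x/L)\big(\sigma_x-\langle\sigma_x\rangle_h\big).
$$

\begin{theorem}\label{t:trivial}
Let $d\ge5$. For all $L\ge1$, $\beta\le\beta_c$, $h\in\R^{\Lambda_L}$ and $k\ge2$,
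\begin{equation}\label{e:trivial}
|\kappa_k(T_L(f))|\le C(d,k)\,\|f\|_\infty^k\,L^{-(d-4)(k-2)/2}.
\end{equation}
Consequently, let $\beta_L\le\beta_c$ and $h_L\in\R^{\Lambda_L}$ be arbitrary sequences. For any bounded $f_1,\dots,f_p$, the vectors $(T_L(f_1),\dots,T_L(f_p))$ are tight. All their subsequential limits are centered Gaussian, possibly degenerate.
\end{theorem}

If $d\ge7$ and $\|h\|_\infty\le b$, one can normalize by the true variance. Indeed, by the FKG inequality the variance of $\sum_x\sigma_x$ is at least the sum of the single-site variances, which is at least $c(d,b)L^d$. So \eqref{e:BE} and (C) give a central limit theorem with error $C(d,b)L^{3-d/2}$, for every such field and every $\beta\le\beta_c$.

\section{Schwarzian Derivative and Proof of Theorem~\ref{t:tree}}\label{s:tree}

For a smooth real function $F$ and a number $\gamma\in\R$, define
$$
\Sc_\gamma F=-F'''(0)+6\gamma F''(0)-6\gamma^2F'(0).
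$$
This expression is linear in $F$. If $F'(0)>0$, then
\begin{equation}\label{e:sup}
\sup_\gamma\Sc_\gamma F=-F'''(0)+\frac{3F''(0)^2}{2F'(0)},
\end{equation}
which is $-F'(0)$ times the Schwarzian derivative of $F$ at $0$. We use the chain rule for the Schwarzian derivative in the following form.

\begin{lemma}\label{l:chain}
Suppose that at the point $F(0)$ a smooth function $\varphi$ satisfies $\varphi'=w$, $\varphi''=-2\rho w$ and $\varphi'''=-2w(\tau-3\rho^2)$. Then
$$
\Sc_\gamma(\varphi\circ F)=w\big[\Sc_{\gamma+\rho F'(0)}F+2\tau F'(0)^3\big].
$$
The hypothesis holds for $\varphi=\tanh$ with $\tau=1$, and for $\varphi=\phi_K$ with $\tau=1-w^2$.
\end{lemma}

\begin{proof}
All derivatives of $F$ are taken at $0$. By the chain rule, both sides equal
$$
w\big[-F'''+6\rho F'F''+2(\tau-3\rho^2)F'^3+6\gamma F''-12\gamma\rho F'^2-6\gamma^2F'\big].
$$
For $\tanh$, take $\rho=\tanh F(0)$. For $\phi_K$, let $p=\tanh(F(0)+K)$, $q=\tanh(F(0)-K)$ and $\rho=(p+q)/2$. Differentiating \eqref{e:phiprime} gives $\phi_K''=-(p^2-q^2)/2=-2\rho w$ and $\phi_K'''=-2w(1-p^2-pq-q^2)$. Finally, $p^2+pq+q^2=3\rho^2+w^2$.
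\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tree}]
Put $\psi=Gv$. For $o\in W\subset V$ and $h\in\R^W$, let $F(t)=H_o^W(h+tv)$. By \eqref{e:cap}, $0\le F'(0)\le\psi_o$. We claim that
\begin{equation}\label{e:Sclaim}
\Sc_\gamma F\le2\sum_{x\in W\setminus\{o\}}I_h^W(o,x)\,\psi_x^3\qquad\text{for all }\gamma\in\R .
\end{equation}

We use induction on $|W|$. By \eqref{e:rec},
$$
F(t)=h_o+tv_o+\sum_j\phi_{K_j}(F_j(t)),\qquad F_j(t)=H^{W'}_{x_j}(h+b_j+tv).
$$
The affine part contributes $-6\gamma^2v_o\le0$ to $\Sc_\gamma F$, which also settles the case $|W|=1$. For the other terms, we combine Lemma~\ref{l:chain}, the induction hypothesis and the bound $0\le F_j'(0)\le\psi_{x_j}$. This gives
$$
\Sc_\gamma(\phi_{K_j}\circ F_j)\le2w_j\Big[\sum_{x\in W'\setminus\{x_j\}}I_j(x)\psi_x^3+\psi_{x_j}^3\Big]=2w_j\sum_{x\in W'}I_j(x)\psi_x^3 .
$$
Summing over $j$ and using \eqref{e:rec} proves \eqref{e:Sclaim}.

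Now take $W=V$ and let $M_o(t)=\langle\sigma_o\rangle_{h+tv}=\tanh F(t)$. By Lemma~\ref{l:chain}, \eqref{e:Sclaim} and \eqref{e:cov},
$$
\Sc_\gamma M_o\le2\big(1-\langle\sigma_o\rangle_h^2\big)\sum_{x\in V}I^V_h(o,x)\psi_x^3=2\sum_{x\in V}\Cov_h(\sigma_o,\sigma_x)\psi_x^3 .
$$
Multiply by $v_o$ and sum over $o$. The $k$th derivative of $\sum_ov_oM_o$ at $0$ is $\kappa_{k+1}(X)$, and $\kappa_2(X)>0$. Hence \eqref{e:sup} gives the first inequality of the theorem. The second follows from $\Cov_h(X,\sigma_x)\le\psi_x$, which is a consequence of \eqref{e:cov} and \eqref{e:cap}.
\end{proof}

\section{Cumulant Bounds and Proof of Theorem~\ref{t:trivial}}\label{s:cumulants}

\subsection{Proof of Theorem~\ref{t:cumulant}}

By Theorem~\ref{t:abstract} and complex conjugation, the function
$$
F(t)=\langle X\rangle_{h+tv}=\sum_{j\ge0}c_jt^j,\qquad c_j=\frac{\kappa_{j+1}(X)}{j!},
$$
is holomorphic in a neighborhood of the closed disc $|t|\le a$. Its coefficients are real, and $\im F\ge0$ on the upper half of the disc. We use Rogosinski's classical argument for such functions \cite{Rog}. For $j\ge1$,
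$$
c_ja^j=\frac2\pi\int_0^\pi\im F(ae^{i\vartheta})\,\sin(j\vartheta)\,d\vartheta .
$$
Since $|\sin j\vartheta|\le j\sin\vartheta$ on $[0,\pi]$, it follows that $|c_j|a^j\le j\,c_1a$. Taking $j=k-1$ proves \eqref{e:cumulant}.

Let $R=a\sqrt{\kappa_2(X)}$, and let $\eta$ be the characteristic function of $(X-\langle X\rangle_h)/\sqrt{\kappa_2(X)}$. For real $t$ with $|t|\le R/8$, the cumulant expansion and \eqref{e:cumulant} give
$$
\Big|\log\eta(t)+\frac{t^2}2\Big|\le\sum_{k\ge3}|t|^kR^{2-k}\le\frac{2|t|^3}R\le\frac{t^2}4 .
$$
Therefore $|\eta(t)-e^{-t^2/2}|\le2R^{-1}|t|^3e^{-t^2/4}$ in this range. By Esseen's smoothing inequality \cite[Section XVI.3]{Fel}, the left side of \eqref{e:BE} is at most
$$
\frac1\pi\int_{-R/8}^{R/8}\frac{|\eta(t)-e^{-t^2/2}|}{|t|}\,dt+\frac{24}{\pi\sqrt{2\pi}}\cdot\frac8R .
$$
Both terms are bounded by an absolute constant times $1/R$. This proves \eqref{e:BE}. \qed

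\subsection{Proof of Corollary~\ref{c:analytic}}

Aizenman, Barsky and Fern\'andez \cite{ABF} proved that $\chi(\beta)<\infty$ for every such interaction and every $\beta<\beta_c$. Put $a_\beta=\frac38\chi(\beta)^{-3/2}$. Apply \eqref{e:cumulant} in $\Lambda_L$ with $v=\one$ and $h=0$. It shows that for $k\ge2$, the $k$th Taylor coefficient of
$$
t\mapsto\frac1{|\Lambda_L|}\log\frac{Z_{\Lambda_L}(t\one)}{Z_{\Lambda_L}(0)}
$$
has modulus at most $\chi(\beta)a_\beta^{2-k}$. The coefficients of order $0$ and $1$ vanish. These functions are thus locally bounded in $|t|<a_\beta$, uniformly in $L$. For real $t$ they converge to the pressure, up to an additive constant. By Vitali's theorem the limit is analytic in the disc. \qed

\subsection{Proof of Theorem~\ref{t:trivial}}

We may assume that $\|f\|_\infty\le1$. Suppose first that $f\ge0$, and let $X=\sum_xf(x/L)\sigma_x$. By \eqref{e:cov}, \eqref{e:cap} and (C), we have $\kappa_2(X)\le|\Lambda_L|\chi\le CL^{d+2}$. By (C) again, $a\ge cL^{-3}$. So \eqref{e:cumulant} gives
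$$
|\kappa_k(T_L(f))|\le C(d,k)\,L^{-k(d+2)/2}\,L^{3(k-2)}\,L^{d+2}=C(d,k)\,L^{-(d-4)(k-2)/2}.
$$

For general $f$, let $f_+$ and $f_-$ be its positive and negative parts. The function
$$
P(s,t)=\kappa_k\big(T_L(sf_++tf_-)\big)
$$
is a polynomial of degree at most $k$, and the preceding bound applies to it on $[0,1]^2$. All norms on the space of such polynomials are equivalent. Hence $|P(1,-1)|\le C(k)\sup_{[0,1]^2}|P|$, which proves \eqref{e:trivial}.

The case $k=2$ gives tightness. Along any subsequence on which the covariance matrix of $(T_L(f_1),\dots,T_L(f_p))$ converges, every linear combination of the coordinates has convergent variance. Its cumulants of order $k\ge3$ tend to zero, because $d>4$. The method of moments and the Cram\'er--Wold theorem show that the limit is centered Gaussian. \qed

\section{Proof of Theorem~\ref{t:gap}}\label{s:gap}

Every finite $\Lambda$ has $\chi\le\chi(\beta)$. Theorem~\ref{t:abstract} therefore gives
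\begin{equation}\label{e:lower}
\theta_*(\beta)\ge\tfrac38\,\chi(\beta)^{-3/2}.
\end{equation}
Both lower bounds now follow from (A).

For the upper bounds, write $\theta=\theta(\beta)$ and fix $L$. The function $t\mapsto Z_{\Lambda_L}(t\one)$ is even and entire of exponential type. By the Lee--Yang theorem, its zeros are of the form $\pm it_j$ with $t_j>0$, and $t_j\ge\theta$ by definition. As in \cite{New}, Hadamard's factorization theorem gives
\begin{equation}\label{e:product}
Z_{\Lambda_L}(t\one)=Z_{\Lambda_L}(0)\prod_j\Big(1+\frac{t^2}{t_j^2}\Big).
\end{equation}
The average magnetization is therefore
$$
m_L(t)=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\langle\sigma_x\rangle_{t\one}=\frac1{|\Lambda_L|}\sum_j\frac{2t}{t^2+t_j^2}.
$$
Since $\theta^2+t_j^2\le2t_j^2$, we obtain $m_L(\theta)\ge\frac12\theta\,m_L'(0)$.

We bound both sides using Griffiths' inequalities. On the left, $m_L(\theta)\le m(\beta_c,\theta)$. On the right, $m_L'(0)$ is the average over $x\in\Lambda_L$ of $\sum_yG(x,y)$. For fixed $N$, all but a vanishing fraction of the sites $x$ satisfy $x+\Lambda_N\subset\Lambda_L$. For these sites, the sum is at least the corresponding sum at the center of $\Lambda_N$. Letting $L\to\infty$ and then $N\to\infty$ gives $\liminf_Lm_L'(0)\ge\chi(\beta)$. Hence
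\begin{equation}\label{e:upper}
\theta\,\chi(\beta)\le2\,m(\beta_c,\theta).
\end{equation}

Let $d\ge5$. Since $\theta>0$, \eqref{e:upper} and (B) give $\theta\le C\chi(\beta)^{-3/2}$. By (A), this is at most $C\varepsilon^{3/2}$.

Let $d=4$. The same steps give $\theta\le C\varepsilon^{3/2}\log^C(3+1/\theta)$. The lower bound already proved shows that $\log(3+1/\theta)\le C\log(1/\varepsilon)$, and the upper bound follows. \qed

\section{Comparison to Naive Bounds}\label{s:naive}

We indicate what two more direct arguments give. Nothing in this section is used above.

At zero field, \eqref{e:product} shows that the total magnetization has $\kappa_4=-12\sum_jt_j^{-4}$. The tree diagram bound then gives $t_j\ge c\,|\Lambda|^{-1/4}\chi^{-1}$ for every $j$. This estimate degenerates as the volume grows. An estimate based in this way on any fixed cumulant has the same defect, since cumulants are proportional to the volume.

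One can also run the induction of Section~\ref{s:abstract} with discs centered at the origin. For small $\zeta$, identity \eqref{e:mobius} yields $|\xi|\le w(|\zeta|+C|\zeta|^2)$, and the quadratic term is really present when $\rho\ne0$. Condition \eqref{e:super} is then replaced by $G(g+C\psi^2)\le\psi$, and the zero-free region has width of order $\chi^{-2}$. This bounds the gap exponent only by $2$. In a critical box it gives a width $L^{-4}$, which proves Gaussianity only for $d>6$. Tangent discs are insensitive to $\rho$, and this is why they reach the exponent $3/2$ and all dimensions $d>4$.

\end{document}
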